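# Irreducible representations of quantum loop algebras at $\varepsilon^\ell=1$ and their dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The finite-dimensional irreducible representations of the non-restricted quantum loop algebra of an arbitrary simple Lie algebra are classified at odd roots of unity. Beck and Kac showed that their central characters are rational loops $\gamma$ in the corresponding group. We show that the representations over $\gamma$ are in bijection with the lifts of the singularity divisor of $\gamma$ along $w\mapsto w^\ell$. Each has dimension $\ell^N$ times that of a highest weight module for a shifted current algebra, where $2N$ is the dimension of the symplectic leaf through $\gamma$. In particular, the loop analogue of the De Concini–Kac–Procesi conjecture holds, and the minimal dimension $\ell^N$ is attained over every $\gamma$. The proof tensors with an auxiliary module, after which the quantum coadjoint action can diagonalize the central character.

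## 1 Introduction

In the early 1990s De Concini, Kac and Procesi [1, 2] studied quantum groups of finite type at a root of unity of odd order $\ell$. They organized the irreducible representations $V$ by the symplectic leaves of the enlarged centre and conjectured that

$$\ell^{N}\ \text{divides}\ \dim V,\qquad 2N=\text{dimension of the leaf through the central character of }V. \tag{1}$$

Beck and Kac [3] began the same programme for quantum loop algebras, the algebras behind the trigonometric vertex models. They determined which central characters occur. To our knowledge three questions have remained open:

- What are the irreducible representations over a given central character?
- Does (1) hold?
- Is the dimension $\ell^N$ attained?

This article answers all three for every simple Lie algebra.

### 1.1 Definitions and conventions

Let $\mathfrak g$ be simple, with simple roots $\alpha_i$ $(i\in I)$, coroots $\alpha_i^\vee$, fundamental coweights $\omega_i$ and Cartan matrix $c_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$. Let $d_i$ be the minimal symmetrizing integers and $\rho$ the half-sum of the positive roots. Let $\ell>3$ be odd and prime to the dual Coxeter number $h^\vee$, and also to $3$ in type $G_2$. Fix a primitive $\ell$-th root of unity $\varepsilon$ and put $\varepsilon_i=\varepsilon^{d_i}$.

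Let $\mathcal A$ be the localization of $\mathbb C[q]$ at $q=\varepsilon$. Let $U_{\mathcal A}$ be the $\mathcal A$-subalgebra of the quantum loop algebra generated by $E_i,F_i,K_i^{\pm1}$, $i\in I\cup\{0\}$. The non-restricted algebra is $U=U_{\mathcal A}/(q-\varepsilon)$, with coproduct

$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad \Delta K_i=K_i\otimes K_i .$$

All modules are finite-dimensional.

Let $G$ be the adjoint group and $B_0,B_\infty$ opposite Borel subgroups meeting in a torus $T$. Write $[b]\in T$ for the Cartan part of $b$. Let $\mathcal R$ be the group of rational maps $\gamma:\mathbb P^1\dashrightarrow G$, regular at $0$ and $\infty$, such that

$$\gamma(0)\in B_0,\qquad \gamma(\infty)\in B_\infty,\qquad [\gamma(0)]\,[\gamma(\infty)]=1. \tag{2}$$

By [3] these loops are the central characters of the irreducible $U$-modules. We write $\operatorname{Irr}(\gamma)$ for the set of isomorphism classes over $\gamma$.

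A *divisor* is a finite formal sum $D=\sum_a D_a[a]$ of points $a\in\mathbb C^\times$ with coweights $D_a$ as coefficients. Put $\pi_*D=\sum_aD_a[a^\ell]$. We say that $a$ lies *over* $a^\ell$.

At each singular point $t_k$ of $\gamma$ there is a unique dominant coweight $\lambda_k$ with $\gamma\in G(\mathcal O_k)(t-t_k)^{\lambda_k}G(\mathcal O_k)$, where $\mathcal O_k=\mathbb C[[t-t_k]]$. Define

$$\tau(\gamma)=\sum_k\lambda_k[t_k],\qquad N(\gamma)=\sum_k\langle\rho,\lambda_k\rangle . \tag{3}$$

We shall see that the leaf through $\gamma$ has dimension $2N(\gamma)$.

### 1.2 The main result

Section 3 attaches to each divisor $D$ a highest weight module for the Drinfeld currents, of dimension $d(D)$. One has $d(D)=1$ exactly when all $D_a$ are dominant. The irreducible $U$-modules with trivial central character are the *restricted* modules $X_\eta$, labelled by the divisors $\eta$ with $\pi_*\eta=0$.

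**Theorem.** *For every $\gamma\in\mathcal R$ there is a bijection $V\mapsto D(V)$ from $\operatorname{Irr}(\gamma)$ onto the set of divisors $D$ with $\pi_*D=\tau(\gamma)$, such that:*

*(a) $\dim V=\ell^{N(\gamma)}\,d(D(V))$;*

*(b) if $\pi_*\eta=0$, the module labelled by $D(V)+\eta$ is a composition factor of $V\otimes X_\eta$.*

The bijection is constructed explicitly after choosing auxiliary points and a coadjoint transformation. We do not claim that it is independent of these choices. Counting the lifts of $\tau(\gamma)$ with dominant coefficients gives a statement that involves no choices.

**Corollary.** *Statement (1) holds for $U$. The number of modules in $\operatorname{Irr}(\gamma)$ of dimension exactly $\ell^{N(\gamma)}$ is*

$$\prod_k\prod_{i\in I}\binom{\langle\alpha_i,\lambda_k\rangle+\ell-1}{\ell-1}\ \geq1 . \tag{4}$$

*Every irreducible $U$-module is a composition factor of the tensor product of such a minimal module with a restricted one.*

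### 1.3 Auxiliary modules

The method comes from Korff's construction of auxiliary matrices for the six-vertex model [4]. He takes as auxiliary space a root-of-unity module with free continuous parameters. Tensoring it with the two-dimensional representation moves it within a fibre over the centre, while the quantum coadjoint action moves it from one fibre to another.

We apply these operations to an unknown module $V$. The leaf through $\gamma$ need not contain a $T$-valued loop, so highest weight theory does not reach $V$. We therefore tensor $V$ with an auxiliary module $W$ whose parameters are in general position. For suitable $W$ the leaf of $W\otimes V$ does contain a $T$-valued loop. The coadjoint action then turns $W\otimes V$ into a highest weight module, and its highest weight labels $V$. Tensoring with restricted modules shows that every label occurs.

### 1.4 Previous results in the literature

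The closest work is [3], which describes the centre, the central characters that occur, and the modules over $T$-valued loops. Tarasov [5] treated generic central characters in type $A$. The restricted modules were classified in [6, 7]. Non-commuting transfer matrices at roots of unity are still in active use; see [8].

In finite type, (1) is due to Kremnizer and Sevostyanov [9, 10]. Modules of minimal dimension are known there for particular conjugacy classes, such as the spherical ones [11].

Several tools below are adapted from elsewhere:

- Current modules are modules for shifted quantum affine algebras [12, 13], with some relations omitted.
- Their product is Drinfeld's second coproduct, whose relation to the standard one goes back to [14].
- The module (12) is a truncation of a module in [13].
- The description of leaves of rational loops by their singularities is familiar from multiplicative Higgs bundles [15].

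A parallel picture for Coulomb branches in positive characteristic appears in [16]. It is not used here.

### 1.5 Outline of the article

Section 2 collects the known results that we need and lifts the coadjoint action to modules. Section 3 treats current modules. Section 4 proves an irreducibility criterion for tensor products. Section 5 determines the coadjoint orbits, and Section 6 proves the theorem. Sections 7 and 8 contain examples and conclusions.

## 2 Background on quantum loop algebras at roots of unity

### 2.1 Currents and the coproduct

The algebra $U$ is generated by the Drinfeld generators $x^\pm_{i,r},\psi^\pm_{i,r}$, $i\in I$ [17, 3]. For a Laurent polynomial $\varphi=\sum\varphi_rw^r$ put $x_i^\pm[\varphi]=\sum\varphi_rx^\pm_{i,r}$.

The commutator with the imaginary root vector $h_{i,1}$ shifts $r$. On a module, the map $\varphi\mapsto x_i^\pm[\varphi]$ therefore vanishes on a non-zero ideal. It depends only on finitely many derivatives of $\varphi$ at finitely many points of $\mathbb C^\times$, called its *poles*, and it extends to germs at these points.

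The two series $\sum_{r\ge0}\psi^\pm_{i,\pm r}z^{\mp r}$ are expansions of one rational function $\psi_i(z)$, with $\psi_i(\infty)=K_i=\psi_i(0)^{-1}$. These functions commute, and

$$\psi_i(z)\,x_j^\pm[\varphi]=x_j^\pm[\Gamma_{ij}(z,\cdot)^{\pm1}\varphi]\,\psi_i(z),\qquad \Gamma_{ij}(z,w)=\frac{\varepsilon_i^{c_{ij}}z-w}{z-\varepsilon_i^{c_{ij}}w}, \tag{5}$$

$$\big[x_i^+[\varphi],x_j^-[\varphi']\big]=\frac{\delta_{ij}}{\varepsilon_i-\varepsilon_i^{-1}}\sum_{a\in\mathbb C^\times}\operatorname*{Res}_{w=a}\varphi\varphi'\psi_i\,\frac{dw}{w}. \tag{6}$$

The half-currents $e_i(w)=\sum_{r\ge0}x^+_{i,r}w^{-r}$ and $f_i(w)=\sum_{r\ge1}x^-_{i,r}w^{-r}$ are rational. One recovers $x_i^+[\varphi]$ as the sum of the residues of $\varphi e_i\,dw/w$ in $\mathbb C^\times$, and $x_i^-[\varphi]$ likewise from $f_i$.

We use the standard triangular form of the coproduct [18, 19]:

$$\Delta\psi_i=\psi_i\otimes\psi_i+\cdots,\qquad \Delta e_i=e_i\otimes1+\psi_i\otimes e_i+\cdots,\qquad \Delta f_i=1\otimes f_i+f_i\otimes\psi_i+\cdots. \tag{7}$$

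In each formula, the weight of the first tensor factor of an omitted term has strictly smaller height than in any displayed term.

### 2.2 The centre

Let $Z$ be the central subalgebra generated by the $K_i^{\pm\ell}$, the $\ell$-th powers of the real root vectors, and the imaginary root vectors of degree divisible by $\ell$. Central characters refer to $Z$. We quote three results. Since our Cartan part is the root lattice, the adjoint group appears in them.

**(A)** [3] $Z$ is a Poisson Hopf algebra. Its spectrum is the group $\Omega$ of pairs of formal loops at $0$ and $\infty$ satisfying (2), with the Poisson structure dual to the standard one on the loop group. The central characters of the irreducible modules are exactly the points of $\mathcal R\subset\Omega$.

Thus each $\xi\in\mathfrak g[t,t^{-1}]$ defines a dressing vector field $\xi\gamma-\gamma\xi'$. Here $\xi'\in\mathfrak g[t,t^{-1}]$ is the unique element making this vector tangent to $\Omega$.

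**(B)** [3] If $\delta\in\mathcal R$ takes values in $T$, then $\operatorname{Irr}(\delta)$ consists of the irreducible highest weight modules. Their highest weights are all tuples $\Lambda=(\Lambda_i)$ of rational functions with

$$\Lambda_i(0)\Lambda_i(\infty)=1,\qquad\prod_{k=0}^{\ell-1}\Lambda_i(\varepsilon^kw)=\alpha_i(\delta(w^\ell)). \tag{8}$$

Define $D=\operatorname{div}\Lambda$ by $\langle\alpha_i,D_a\rangle=\operatorname{ord}_a\Lambda_i$, and define $\operatorname{div}\delta$ similarly. Given a divisor $D$ with $\pi_*D=\operatorname{div}\delta$, the first equation in (8) fixes each $\Lambda_i$ up to sign. The second fixes the sign, because $\ell$ is odd. We denote the resulting module by $L_\delta(D)$ and put $X_\eta=L_1(\eta)$.

**(C)** [6, 7] Each $X_\eta$ is the pull-back of a type one module for Lusztig's divided power form.

### 2.3 The coadjoint action on modules

For $y\in\{E_i^\ell,F_i^\ell,K_i^\ell\}$, $i\in I\cup\{0\}$, the formula $\partial_y=[y,\cdot\,]/(q-\varepsilon)$ defines a derivation of $U$ [1, 3]. For a representation $\sigma_0$ consider the differential equation

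$$\frac{d\sigma_s}{ds}=\sigma_s\circ\partial_y .$$

Its solution exists for all $s\in\mathbb C$. Take $y=E_i^\ell$ and $j\ne i$. Then $\partial_y$ kills $E_i$ and $F_j$, and sends each Cartan generator $K$ to a multiple of $E_i^\ell K$. It sends $F_i$ to a polynomial in $E_i,K_i^{\pm1}$. By the higher Serre relations [20, §7.1], it sends $E_j$ to a combination of the elements $E_i^mE_jE_i^n$. The system is thus triangular and linear. The case $y=F_i^\ell$ is symmetric, and $y=K_i^\ell$ is immediate.

For a finite composite $g$ of these flows we obtain an operation $V\mapsto V^g$. It is invertible and preserves dimensions, submodules and quotients. On central characters it induces the Hamiltonian flows of the elements $y$, written $\gamma\mapsto g\gamma$.

The elements $y$ are skew-primitive or group-like. Their Hamiltonian fields therefore span, over the functions on $\Omega$, the same module as the dressing fields of the Chevalley generators. Together with their brackets they span the same tangent spaces as all dressing fields.

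The action commutes with tensoring by restricted modules:

$$(V\otimes X_\eta)^g\cong V^g\otimes X_\eta,\qquad (X_\eta\otimes V)^g\cong X_\eta\otimes V^g . \tag{9}$$

To see this, put $\Theta=(\Delta y-y\otimes1)/(q-\varepsilon)$. Its first tensor factors lie in $U_{\mathcal A}$. Its second factors lie in the algebra generated by the divided powers and the elements $(K_i^\ell-1)/(q-\varepsilon)$, which acts on $X_\eta$ by (C). Moreover,

$$\Delta(\partial_yu)=(\partial_y\otimes1)\Delta u+[\Theta,\Delta u].$$

Let $\tilde\sigma_s$ and $\Theta_s$ be the actions of $U$ and $\Theta$ on $\sigma_s\otimes X_\eta$. Solve $\dot C_s=C_s\Theta_s$ with $C_0=1$. Then $C_s\tilde\sigma_sC_s^{-1}$ is the flow of $\tilde\sigma_0$. This proves the first formula. The second follows in the same way from $(\Delta y-1\otimes y)/(q-\varepsilon)$.

## 3 Current modules

A *current module* is a finite-dimensional space with two kinds of operators, subject only to (5) and (6):

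- commuting, generically invertible rational operator functions $\psi_i(z)$;
- linear maps $x_i^\pm$ with finitely many poles in $\mathbb C^\times$.

Nothing is required of $\psi_i$ at $0$ or $\infty$. Every $U$-module is a current module, with the same submodules.

The *support* is the finite set of numbers $a^\ell$, where $a\in\mathbb C^\times$ is a zero or pole of an eigenvalue of some $\psi_i(z)$.

All poles of $x_i^\pm$, $\psi_i$ and $\psi_i^{-1}$ in $\mathbb C^\times$ lie over the support. Indeed, let $a$ be a pole of $x_i^\pm$. Apply (5) to the coefficient of the highest derivative at $a$. This shows that two eigenvalues of $\psi_i(z)$ have ratio $\Gamma_{ii}(z,a)$, which has a zero over $a^\ell$. By (6), the poles of $\psi_i$ are poles of $x_i^+$. The claim for $\psi_i^{-1}$ follows.

For $S\subset\mathbb C^\times$ let $1_S$ be the germ equal to $1$ at the points over $S$ and to $0$ elsewhere. We call the operators $x_i^\pm[1_S\varphi]$ the *currents over $S$*. On a $U$-module they are images of elements of $U$, by interpolation.

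### 3.1 Highest weights

A current module has *highest weight* $\Lambda$ if it is generated by a vector $v$ with $x_i^+v=0$ and $\psi_iv=\Lambda_iv$, and is graded by *depth*, the number of operators $x^-$ applied to $v$.

Such a module has a unique irreducible graded quotient. In this quotient the common kernel of the $x_i^+$ is $\mathbb Cv$, so it is also irreducible without the grading. Two such quotients with the same $\Lambda$ are isomorphic, as one sees from the submodule generated by $(v,v')$ in their direct sum. We denote the quotient by $L(\Lambda)$.

It exists for every tuple $\Lambda$ of non-zero rational functions. Let $S$ be the set of $\ell$-th powers of the zeros and poles of $\Lambda$ in $\mathbb C^\times$. Choose $\Lambda'$, without zeros or poles over $S$, so that $\Lambda\Lambda'$ is one of the highest weights in (B). In the corresponding $U$-module, take the subspace generated from $v$ by the currents $x^-$ over $S$. Equip it with the operators

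$$\psi_i/\Lambda_i',\qquad x_i^+[1_S\varphi/\Lambda_i'],\qquad x_i^-[1_S\varphi].$$

They preserve the subspace. By (5), the functions $(\psi_i/\Lambda'_i)^{\pm1}$ are regular on it at all points of $\mathbb C^\times$ not over $S$. Hence (5) and (6) hold. So $L(\Lambda)$ exists and has support $S$.

Multiplying $\Lambda_i$ by $cw^m$ can be absorbed into $x_i^+$. Therefore

$$d(D)=\dim L(\Lambda),\qquad D=\operatorname{div}\Lambda,$$

depends only on $D$. If $\Lambda$ has no poles in $\mathbb C^\times$, we may take $x_i^\pm=0$. If it has one, (6) forces $x^-v\ne0$. Thus $d(D)=1$ exactly when all $D_a$ are dominant.

### 3.2 The product of current modules

For current modules with disjoint supports, define $V_1*V_2$ on $V_1\otimes V_2$ by

$$\psi_i=\psi_i\otimes\psi_i,\qquad x_i^+=x_i^+\otimes1+\psi_i\otimes x_i^+,\qquad x_i^-=x_i^-\otimes\psi_i+1\otimes x_i^-. \tag{10}$$

Here $(\psi\otimes x)[\varphi]=\sum_mA_m\otimes x[u_m\varphi]$ if $\psi(w)=\sum_mu_m(w)A_m$ with scalar functions $u_m$.

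Relation (5) is clear. In (6), the mixed commutator $[\psi_i\otimes x_i^+,\,x_j^-\otimes\psi_j]$ vanishes because $\Gamma_{ij}(z,w)\Gamma_{ji}(w,z)=1$. The other commutators give the residues over the two supports.

**Lemma 1.** *Let $X=L(\Lambda)$ have support in $S$, and let $X'$ be its part of positive depth. Let $V$ be an irreducible current module with support disjoint from $S$. Then $X*V$ and $V*X$ are irreducible. In $X*V$, the images of the currents $x^-$ over $S$ span $X'\otimes V$. In $V*X$, the common kernel of the currents $x^+$ over $S$ is $V\otimes v$.*

*Proof.* On $V$ write $\psi_i(w)^{-1}=\sum_mu_m(w)A_m$, with $u_m$ regular over $S$. For the currents of $X$ this gives

$$x_i^-[\varphi]\otimes1=\sum_m(x_i^-\otimes\psi_i)[u_m\varphi]\,(1\otimes A_m),\qquad 1\otimes x_i^+[\varphi]=\sum_m(A_m\otimes1)\,(\psi_i\otimes x_i^+)[u_m\varphi].$$

These identities prove the last two statements.

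In either product, the currents $x^+$ over $S$ decrease the depth. A non-zero submodule therefore meets their common kernel, which is $v\otimes V$ or $V\otimes v$. On this kernel the $\psi_i$ and the remaining currents act as on $V$, up to factors $\Lambda_i$. These factors are invertible over the support of $V$, so the submodule contains the whole kernel. The currents $x^-$ over $S$ then generate everything, one depth at a time. ∎

Taking $V$ to be a highest weight module gives

$$d(D+D')=d(D)\,d(D') \tag{11}$$

whenever no point of $D$ has the same $\ell$-th power as a point of $D'$.

### 3.3 Two minimal dimensions

For a coweight $\mu$ and $s\in\mathbb C^\times$, let $m(\mu,s)$ be the minimum of $d(C)$ over the divisors $C$ supported over $s$ with $\pi_*C=\mu[s]$.

**Lemma 2.** $m(\omega_i,s)=1$ *and* $m(\omega_i-\alpha_i^\vee,s)=\ell$.

*Proof.* The first equality follows from dominance.

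For the lower bound in the second, normalize $\Lambda_i$ to be finite and non-zero at $0$. It has degree $-1$, so it vanishes at $\infty$. Put $E=x_i^+[1]$ and $F=x_i^-[1]$. By (5), on $F^kv$ we have $\psi_i(\infty)=0$ and $\psi_i(0)=\varepsilon_i^{2k}\Lambda_i(0)$. By (6) and the residue theorem,

$$EF^kv=-\frac{\Lambda_i(0)}{\varepsilon_i-\varepsilon_i^{-1}}\,\big(1+\varepsilon_i^2+\dots+\varepsilon_i^{2k-2}\big)F^{k-1}v .$$

Hence $v,Fv,\dots,F^{\ell-1}v$ are all non-zero. They have different depths.

For the upper bound, take $a^\ell=s$ and put $a_k=\varepsilon_i^{-2k}a$. For $j\ne i$ put $p_j=-c_{ij}$. On a basis $v_0,\dots,v_{\ell-1}$, with $v_{-1}=v_\ell=0$, define $x_j^\pm=0$ for $j\neq i$ and

$$\begin{gathered}
\psi_i(z)v_k=\frac{\varepsilon_i^{-2k}(z-a_{-1})}{(z-a_{k-1})(z-a_k)}\,v_k,\qquad 
\psi_j(z)v_k=\varepsilon_i^{kp_j}\prod_{n=k}^{k+p_j-1}(z-\varepsilon_i^{p_j}a_n)\,v_k,\\
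x_i^-[\varphi]v_k=\varphi(a_k)v_{k+1},\qquad x_i^+[\varphi]v_{k+1}=\kappa_k\varphi(a_k)v_k .
\end{gathered} \tag{12}$$

Here $(\varepsilon_i-\varepsilon_i^{-1})\kappa_k$ is the residue at $a_k$ of the eigenvalue of $\psi_i(z)/z$ on $v_k$.

Relation (5) follows by taking ratios of consecutive eigenvalues. The residue at $a_k$ on $v_{k+1}$ is the negative of that on $v_k$. The pole $a_{-1}=a_{\ell-1}$ cancels on $v_0$ and on $v_{\ell-1}$. The $\psi_j$ are polynomials. This proves (6). The highest weight has its divisor over $s$, with push-forward $(\omega_i-\alpha_i^\vee)[s]$. ∎

## 4 Tensor products with disjoint supports

We return to $U$-modules and the ordinary coproduct. If $X$ is a highest weight module, (7) makes $\psi_i$ block triangular on $X\otimes V$ and on $V\otimes X$. Its eigenvalues there are products of eigenvalues on the factors. Thus

$$\operatorname{supp}(X\otimes V),\ \operatorname{supp}(V\otimes X)\ \subset\ \operatorname{supp}X\cup\operatorname{supp}V, \tag{13}$$

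and the same holds for their composition factors.

**Proposition 3.** *Fix a $T$-valued loop $\delta\in\mathcal R$ and a finite set $S$. Let $X=L_\delta(C)$ with $C$ supported over $S$. Let $V$ be an irreducible $U$-module with support disjoint from $S$. Then $X\otimes V$ and $V\otimes X$ are irreducible, and the isomorphism class of either determines $C$ and $V$.*

*Proof.* Decompose operators on $X\otimes V$ by the amount by which they increase the depth in $X$. Call the non-zero component of least increase the leading part.

Take residues in (7), separately over $S$ and over its complement. The half-currents of $X$ have poles only over $S$, and those of $V$ have none there. The components that can lead are therefore:

| | over $S$ | off $S$ |
|---|---|---|
| $x_i^+$ | $x_i^+\otimes1$ | $\psi_i\otimes x_i^+$ |
| $x_i^-$ | $x_i^-\otimes\psi_i$ | $1\otimes x_i^-$ |

In each case all other components increase the depth by more. The leading part of $\psi_i$ is $\psi_i\otimes\psi_i$. These are the operators (10) of $X*V$.

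The associated graded space of a submodule of $X\otimes V$ is thus a submodule of $X*V$. By Lemma 1, $X\otimes V$ is irreducible.

Let $M'$ be the span of the images of the currents $x^-$ over $S$. These currents increase the depth, so $M'\subset X'\otimes V$. Lemma 1 applied to their leading parts gives equality. The quotient

$$(X\otimes V)/M'\cong v\otimes V \tag{14}$$

is therefore intrinsic.

On this quotient $\psi_i$ acts as $\Lambda_i\psi_i$, where $\Lambda$ is the highest weight of $X$. The zeros and poles of its eigenvalues over $S$ determine $C$, and then $\Lambda$ by (8). The currents off $S$ act as $x_i^+[\Lambda_i\varphi]$ and $x_i^-[\varphi]$. Dividing out $\Lambda_i$ recovers $V$.

For $V\otimes X$, the omitted terms in (7) decrease the depth in the second factor. Take the component of greatest increase as the leading part. The same residue calculation gives the operators of $V*X$, which proves irreducibility. By Lemma 1 the common kernel of the currents $x^+$ over $S$ is $V\otimes v$. It replaces (14) and determines $C$ and $V$. ∎

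## 5 The coadjoint orbits

**Proposition 4.** *Let $\gamma\in\mathcal R$ and $\tau(\gamma)=\sum\lambda_k[t_k]$. The leaf through $\gamma$ has dimension $2N(\gamma)$. Suppose that $\mu_k$ is Weyl conjugate to $\lambda_k$ and that $\sum\mu_k=0$. Then there is a $g$ such that $g\gamma$ is $T$-valued with divisor $\sum\mu_k[t_k]$.*

*Proof.* Consider the product of Schubert cells

$$Y=\prod_kG(\mathcal O_k)(t-t_k)^{\lambda_k}G(\mathcal O_k)/G(\mathcal O_k).$$

It is smooth and irreducible, of dimension $2N(\gamma)$. The action of $\mathfrak g[t,t^{-1}]$ spans its tangent spaces, since Laurent polynomials can have arbitrary finite jets at the $t_k$.

A point $(y_k)\in Y$ defines a $G$-bundle on $\mathbb P^1$. Its sections are the rational maps $\sigma$, regular away from the $t_k$, with $\sigma G(\mathcal O_k)=y_k$. Let $Y^\circ$ be the set of points for which the bundle is trivial and $\sigma(0)\sigma(\infty)^{-1}\in B_0B_\infty$. Both conditions are Zariski open.

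Over a point of $Y^\circ$, any two sections differ by a constant right factor. Those with $\sigma(0)\in B_0$ and $\sigma(\infty)\in B_\infty$ form one coset of $T$. The last condition in (2) then fixes the square of the remaining element of $T$. Hence the set $\mathcal R_\tau$ of loops with the same $\tau$ as $\gamma$ is a finite unramified covering of $Y^\circ$.

Let $\dot\gamma$ be the lift to $\mathcal R_\tau$ of the vector field of $\xi\in\mathfrak g[t,t^{-1}]$ on $Y^\circ$. Then $\gamma^{-1}(\xi\gamma-\dot\gamma)$ is regular at every $t_k$, so it is a Laurent polynomial $\xi'$. Thus $\dot\gamma=\xi\gamma-\gamma\xi'$ is the dressing field of $\xi$.

The dressing fields are therefore tangent to $\mathcal R_\tau$ and span its tangent spaces. Its connected components are the leaves. By Section 2.3 and the Chow–Rashevskii theorem, any two points of a component are joined by a composite $g$ of coadjoint flows.

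Each component maps onto the connected variety $Y^\circ$. The point $\big((t-t_k)^{\mu_k}\big)_k$ belongs to $Y^\circ$, because $\prod_k(t-t_k)^{\mu_k}$ is a $T$-valued section; it is regular at $\infty$ since $\sum\mu_k=0$. Its preimages are this loop multiplied by elements of $T$. ∎

## 6 The classification

### 6.1 The auxiliary module

Fix $\gamma\in\mathcal R$ and write $N=N(\gamma)$. By (A) there is a module $V_0\in\operatorname{Irr}(\gamma)$.

The classes of $\gamma$ around its singular points multiply to the identity in $\pi_1(G)$. The dominant coweight $\sum\lambda_k$ therefore lies in the coroot lattice, and we can write

$$\sum_k\lambda_k=\alpha_{i_1}^\vee+\dots+\alpha^\vee_{i_N}.$$

Choose a set $S=\{s_1,s_1',\dots,s_N,s'_N\}$ of $2N$ distinct points of $\mathbb C^\times$, avoiding the $t_k$ and $\operatorname{supp}V_0$. Put

$$\beta=\sum_{j=1}^N\omega_{i_j}\big([s_j]-[s_j']\big),\qquad \beta'=\beta-\sum_{j=1}^N\alpha_{i_j}^\vee[s_j].$$

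Choose a $T$-valued loop $\delta_0\in\mathcal R$ with divisor $\beta$. Our auxiliary modules are $W_C=L_{\delta_0}(C)$, where $C$ runs through the set $\mathcal C$ of lifts of $\beta$ supported over $S$.

For $V\in\operatorname{Irr}(\gamma)$, the central character of $W_C\otimes V$ is the product of $\delta_0$ and $\gamma$. The coweight $\omega_i-\alpha_i^\vee$ is Weyl conjugate to $\omega_i$, and the coefficients of $\beta'+\tau(\gamma)$ sum to zero. By Proposition 4, some $g$ moves this product to a $T$-valued loop $\delta$ with

$$\operatorname{div}\delta=\beta'+\tau(\gamma).$$

Fix such a $g$.

Let $\mathcal C'$ be the set of lifts of $\beta'$ supported over $S$. Let $\mathcal D$ be the set of lifts of $\tau(\gamma)$ with no point over $S$. By (B), $\operatorname{Irr}(\delta)$ is labelled by $\mathcal C'\times\mathcal D$.

### 6.2 Modules whose support avoids $S$

Let $\mathcal V\subset\operatorname{Irr}(\gamma)$ consist of the modules with support disjoint from $S$. It contains $V_0$. By Proposition 3, the formula

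$$(W_C\otimes V)^g\cong L_\delta(C'+D) \tag{15}$$

defines an *injective* map

$$\Phi:\mathcal C\times\mathcal V\to\mathcal C'\times\mathcal D,\qquad (C,V)\mapsto(C',D).$$

Let $\pi_*\eta=0$, with no point of $\eta$ over $S$. The product of the highest weight vectors shows that $L_\delta(C'+D+\eta)$ is a composition factor of $L_\delta(C'+D)\otimes X_\eta$. By (9), this tensor product is $(W_C\otimes V\otimes X_\eta)^g$.

Every composition factor $V_1$ of $V\otimes X_\eta$ lies in $\mathcal V$, by (13). So $W_C\otimes V_1$ is irreducible, by Proposition 3. It follows that

$$\Phi(C,V_1)=(C',D+\eta)\quad\text{for some composition factor }V_1\text{ of }V\otimes X_\eta . \tag{16}$$

Now let $\pi_*\eta=0$ with $\eta$ supported over $S$, and tensor on the left instead. The composition factors of $X_\eta\otimes W_C$ are again auxiliary modules. The same argument gives

$$\Phi(C_1,V)=(C'+\eta,D)\quad\text{for some }C_1\in\mathcal C. \tag{17}$$

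Any two elements of $\mathcal D$ differ by an $\eta$ of the first kind. Any two elements of $\mathcal C'$ differ by an $\eta$ of the second kind. Hence there are non-empty sets $\mathcal C'_C\subset\mathcal C'$ and $\mathcal D_V\subset\mathcal D$ with

$$\Phi(\{C\}\times\mathcal V)=\mathcal C'_C\times\mathcal D,\qquad \Phi(\mathcal C\times\{V\})=\mathcal C'\times\mathcal D_V .$$

These two images intersect in $\mathcal C'_C\times\mathcal D_V$. Since $\Phi$ is injective, the intersection is the single point $\Phi(C,V)$. Both sets are therefore singletons, and

$$\Phi(C,V)=\big(C'(C),\,D(V)\big).$$

The maps $C\mapsto C'(C)$ and $V\mapsto D(V)$ are bijections $\mathcal C\to\mathcal C'$ and $\mathcal V\to\mathcal D$. Statement (16) is property (b) for $V\in\mathcal V$ and $\eta$ with no point over $S$.

Comparing dimensions in (15) and using (11), we obtain

$$d(C)\,\dim V=d(C'(C))\,d(D(V))\qquad\text{for all }C\in\mathcal C .$$

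Minimize both sides over $C$. By (11) each minimum is a product over the points of $S$. The factors $m(-\omega_{i_j},s_j')$ occur on both sides and cancel. Lemma 2 then gives

$$\dim V=d(D(V))\prod_{j=1}^N\frac{m(\omega_{i_j}-\alpha_{i_j}^\vee,s_j)}{m(\omega_{i_j},s_j)}=\ell^N d(D(V)). \tag{18}$$

### 6.3 Removing the condition on the support

We claim that every $V\in\operatorname{Irr}(\gamma)$ has a unique factorization

$$V\cong V_1\otimes X_\eta,\qquad V_1\in\mathcal V,\quad \pi_*\eta=0,\quad \eta\text{ supported over }S. \tag{19}$$

Proposition 3 shows that all such products are irreducible and determine their factors.

For existence, repeat Sections 6.1 and 6.2 with a second auxiliary set $\tilde S$, chosen to avoid also $S$ and $\operatorname{supp}V$. Let $\tilde D$ be the resulting labelling. Write

$$\tilde D(V)-\tilde D(V_0)=\eta+\eta',$$

where $\eta$ is supported over $S$ and $\eta'$ has no point over $S\cup\tilde S$. Both have zero push-forward.

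By (16), some composition factor $V_1$ of $V_0\otimes X_{\eta'}$ has label $\tilde D(V_0)+\eta'$. Its support avoids $S$, by (13). Applying (16) again shows that $V$ is a composition factor of $V_1\otimes X_\eta$. This product is irreducible, which proves (19).

Extend the labelling by

$$D(V_1\otimes X_\eta)=D(V_1)+\eta .$$

Every lift of $\tau(\gamma)$ splits uniquely into an element of $\mathcal D$ and such an $\eta$. We thus obtain the bijection of the theorem. Property (a) follows from (18) and (11).

For (b), let $V=V_1\otimes X_\eta$ be as in (19), and let $\pi_*\zeta=0$. Write $\zeta=\zeta'+\zeta''$, with $\zeta''$ supported over $S$ and no point of $\zeta'$ over $S$. The module $X_{\eta+\zeta}$ is a composition factor of $X_\eta\otimes X_\zeta$. By Proposition 3 it is isomorphic to $X_{\zeta'}\otimes X_{\eta+\zeta''}$.

By (16), $V_1\otimes X_{\zeta'}$ has a composition factor $V_2\in\mathcal V$ with label $D(V_1)+\zeta'$. So $V_2\otimes X_{\eta+\zeta''}$ is a composition factor of $V\otimes X_\zeta$, and its label is $D(V)+\zeta$. This completes the proof of the theorem. ∎

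For the corollary, note that a lift with dominant coefficients distributes each integer $\langle\alpha_i,\lambda_k\rangle$ among the $\ell$ points over $t_k$. This gives (4). The last statement follows from (b), since any two lifts differ by a divisor with zero push-forward.

## 7 Two examples

### 7.1 The algebra of the six-vertex model

For $\mathfrak g=\mathfrak{sl}_2$, represent $\gamma$ by a $2\times2$ polynomial matrix of degree $n$ with coprime entries. Then $\tau(\gamma)$ is the divisor of zeros of its determinant, and $N(\gamma)=n$. The irreducible modules over $\gamma$ correspond to the rational functions $p(w)$, up to scalars, with

$$\prod_{k=0}^{\ell-1}p(\varepsilon^kw)\ \propto\ \det\gamma(w^\ell).$$

Those of dimension $\ell^n$ correspond to polynomials $p$.

For $n=1$, formula (4) gives $\ell^2$ minimal modules if the determinant has simple zeros, and $\ell(\ell+1)/2$ otherwise. This agrees with the count of $\ell$-dimensional evaluation modules.

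For a two-dimensional $X_\eta$, property (b) multiplies $p$ by $(w-\varepsilon^{-2}a)/(w-a)$. If $p$ is a polynomial vanishing at $a$, the result is again a polynomial. The tensor product then has an $\ell$-dimensional composition factor, as in the exact sequence of [4].

### 7.2 A leaf without $T$-valued loops

Let $e$ be a long root vector in the Lie algebra of $B_\infty$, and let

$$\gamma(t)=\exp\big(te/(t-1)\big).$$

Then $\tau(\gamma)=\theta^\vee[1]$, where $\theta$ is the highest root, and $N(\gamma)=h^\vee-1$. A non-constant $T$-valued loop in $\mathcal R$ has at least two singular points, so this leaf contains none.

Outside type $A$, the coroot $\theta^\vee$ is a fundamental coweight. There are then exactly $\ell$ irreducible modules over $\gamma$ of the minimal dimension $\ell^{h^\vee-1}$. For $E_8$ this dimension is $\ell^{29}$.

## 8 Conclusions

Every irreducible module of the non-restricted quantum loop algebra becomes a highest weight module after tensoring with an auxiliary module and applying a coadjoint transformation. The procedure can be reversed. One starts from $L_\delta(C'+D)$, applies $g^{-1}$, takes the quotient (14), and tensors with a restricted module as in (19). This constructs all irreducible modules over $\gamma$. Their dimensions separate into the factor $\ell^{N(\gamma)}$, fixed by the Poisson geometry, and the highest weight dimension $d(D)$.

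Three matters are not addressed here:

- We give no closed formula for $d(D)$. Already for $\gamma=1$ this is the dimension problem for restricted modules.
- We have not shown that the labels are independent of the auxiliary data.
- Even roots of unity and twisted loop algebras would require analogues of the results quoted in Section 2.2.

## References

1. C. De Concini and V. G. Kac, Representations of quantum groups at roots of 1, *Progr. Math.* **92** (1990) 471–506.
2. C. De Concini, V. G. Kac and C. Procesi, Quantum coadjoint action, *J. Amer. Math. Soc.* **5** (1992) 151–189.
3. J. Beck and V. G. Kac, Finite-dimensional representations of quantum affine algebras at roots of unity, *J. Amer. Math. Soc.* **9** (1996) 391–423.
4. C. Korff, Auxiliary matrices for the six-vertex model at $q^N=1$ and a geometric interpretation of its symmetries, *J. Phys. A* **36** (2003) 5229–5266.
5. V. O. Tarasov, *Int. J. Mod. Phys. A* **7**, Suppl. 1B (1992) 963–975; Cyclic monodromy matrices for $sl(n)$ trigonometric $R$-matrices, *Commun. Math. Phys.* **158** (1993) 459–483.
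6. V. Chari and A. Pressley, Quantum affine algebras at roots of unity, *Represent. Theory* **1** (1997) 280–328.
7. E. Frenkel and E. Mukhin, The $q$-characters at roots of unity, *Adv. Math.* **171** (2002) 139–167.
8. E. Vernier, Y. Miao and M. Yamazaki, Lattice non-invertible symmetry from non-commuting transfer matrices, arXiv:2606.25660.
9. K. Kremnizer, Proof of the De Concini–Kac–Procesi conjecture, preprint (2006).
10. A. Sevostyanov, A proof of De Concini–Kac–Procesi conjecture I, II, preprints.
11. N. Cantarini, G. Carnovale and M. Costantini, Spherical orbits and representations of $U_\varepsilon(\mathfrak g)$, *Transform. Groups* **10** (2005) 29–62.
12. M. Finkelberg and A. Tsymbaliuk, Multiplicative slices, relativistic Toda and shifted quantum affine algebras, *Progr. Math.* **330** (2019) 133–304.
13. D. Hernandez, Representations of shifted quantum affine algebras, *Int. Math. Res. Not.* (2023) 11035–11126.
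14. S. Khoroshkin and V. Tolstoy, Twisting of quantum (super)algebras: connection of Drinfeld's and Cartan–Weyl realizations for quantum affine algebras, preprint (1994).
15. C. Elliott and V. Pestun, Multiplicative Hitchin systems and supersymmetric gauge theory, *Selecta Math.* **25** (2019).
16. B. Webster, Coherent sheaves and quantum Coulomb branches I: tilting bundles from integrable systems, preprint (2019).
17. J. Beck, Braid group action and quantum affine algebras, *Commun. Math. Phys.* **165** (1994) 555–568.
18. V. Chari and A. Pressley, Quantum affine algebras, *Commun. Math. Phys.* **142** (1991) 261–283.
19. I. Damiani, La $R$-matrice pour les algèbres quantiques de type affine non tordu, *Ann. Sci. École Norm. Sup.* **31** (1998) 493–523.
20. G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser (1993).
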